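# Undirected Minimum-Cost, Vertex-Capacitated and p-Norm Flows in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute $(1+\varepsilon)$-approximate minimum-cost flows in undirected graphs, with capacities and costs on edges and vertices, in $m\,\varepsilon^{-3}\operatorname{polylog} n$ time. The previous best bound was $m^{1+o(1)}$, even for constant $\varepsilon$, and even with only edge capacities or with no costs. The result extends to $k$ commodities with a factor $k$ in the time. It also gives weighted $p$-norm flows to high accuracy in $m\operatorname{polylog} n$ time for every fixed $p\in(1,\infty)$.

## 1. Introduction

Let $G=(V,E)$ be a connected undirected multigraph with $n$ vertices, $m$ edges, vertex capacities $c_v$ and edge lengths $\ell_e$. A flow is a vector $f\in\mathbb R^E$ relative to a fixed orientation, and $\partial f$ is its vector of net outflows. For a family $f=(f_i)$ of flows, put

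$$|f|_e=\sum_i|f_i(e)|,\qquad \operatorname{load}_f(v)=\sum_{e\ni v}|f|_e,\qquad \operatorname{cost}(f)=\sum_e\ell_e|f|_e .$$

We use the same notation for walks and for nonnegative vectors on arcs (oriented edges), counting multiplicities.

Throughout, $N$ is a sufficiently large upper bound on $n,m,k$ and $1/\varepsilon$. The notation $\tilde O$ hides powers of $\log N$, and "with high probability" means $1-N^{-C}$ for any desired constant $C$. Time counts arithmetic operations.

### Previous results

Two special cases have nearly linear approximation schemes.

- Edge capacities without costs were handled by Peng [P16], building on [S13, KLOS14, RST14], and for $k$ commodities by Sherman [S17].
- Costs without capacities (transshipment) were handled by Li [L20] and by Andoni, Stein and Zhong [ASZ20].

For capacities together with costs, and for vertex capacities, the known bounds on general graphs have superpolylogarithmic overhead.

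- Bernstein, Probst Gutenberg and Saranurak [BGS21] gave an $m^{1+o(1)}$-time approximation scheme.
- Chen et al. [C+22] solved the exact directed problem in $m^{1+o(1)}$ time. The bound in [B+24] is $m\,2^{O(\log^{3/4}m\log\log m)}$. See [KMPS26] for a recent simplification of the primal approach.
- Haeupler, Jiang, Long, Saranurak and Wang [H+25] gave a parallel approximation scheme with $km^{1+o(1)}$ work and $m^{o(1)}$ depth.

Nearly linear time was known for dense graphs, through the $\tilde O(m+n^{1.5})$ bound of [B+21], and for special classes such as planar graphs. In November 2026, Kolmogorov [K26] still treats a nearly linear approximate min-cost flow solver as hypothetical. For weighted $p$-norm flows, nearly linear time was known for $p=2$ [ST04], and $m^{1+o(1)}$ time for other $p$ [C+22], following [KPSW19].

### New results

**Theorem 1.** Let all $c_v$, all $\ell_e$ and a budget $B$ lie in $[1,N]$. Let $b_1,\dots,b_k\in[-N,N]^V$ each sum to zero, and let $0<\varepsilon\le 1/2$. In $\tilde O(km\varepsilon^{-3})$ time, with high probability, one can compute one of the following:

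- **(a)** flows $f=(f_i)$ with $\partial f_i=b_i$, $\operatorname{load}_f\le(1+\varepsilon)c$ and $\operatorname{cost}(f)\le(1+\varepsilon)B$;
- **(b)** prices $y\in\mathbb R^V_{\ge0}$ and $\lambda\ge0$ such that every family $f$ with $\partial f_i=b_i$ satisfies
$$\langle y,\operatorname{load}_f\rangle+\lambda\operatorname{cost}(f)>\langle y,c\rangle+\lambda B .$$

Outcome (b) proves that the instance is infeasible. In outcome (a), the demands are met exactly.

**Corollary 2.** In an undirected graph with polynomially bounded nonnegative integer data, the following can be computed in $\tilde O(m\varepsilon^{-3})$ time with high probability:

1. an $s$–$t$ flow that obeys given edge capacities, vertex capacities and a budget on edge and vertex costs, and has at least $1-\varepsilon$ times the largest possible value;
2. a $(1+\varepsilon)$-approximate minimum $s$–$t$ vertex cut.

**Theorem 3.** Fix $p\in(1,\infty)$. Let $w\in[1,N]^E$, and let $b$ sum to zero with $1\le\|b\|_\infty\le N$. In $\tilde O_p(m)$ time, with high probability, one can compute $f$ with $\partial f=b$ that minimizes $\sum_e w_e|f_e|^p$ within a factor $1+1/N$.

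Our algorithms are sequential. We do not improve the depth bound of [H+25], or any bound for exact or directed min-cost flow.

### Approach and credit

We follow the strategy of Agarwal, Khanna, Li, Patil, Wang, White and Zhong [A+24] for parallel maximum flow, which develops that of [P16]. It has three parts.

- **Boosting.** Use a crude routing structure only to compute accurate flows. From those flows, build a new structure whose quality does not depend on the old one.
- **Extraction.** Serve every subproblem from the global structure, instead of recursing to build a new one.
- **Shortcutting.** Represent flow paths implicitly, by repeatedly merging pairs of arcs.

Their structure is a tree. No analogous oblivious routing exists for vertex capacities [HKLR07], so we use a context-free grammar of size $\tilde O(m)$ instead. It generates every path, with back-and-forth detours to cluster centers inserted. A linear program counts uses of the grammar's rules and requires the detours to cancel. Relative errors in this program accumulate only additively across the levels of the grammar, and the uncancelled detours can be rerouted cheaply. We boost once per length scale.

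Other borrowed ideas are stars on length-constrained clusters [HRG22, H+25], scaled-down stars that are later unfolded [B+25], bottom-up construction [LRW25], the cut-matching game [KRV06, RST14], and iterative refinement [AKPS19]. Lemma 4 extends Young's increase-only method with lazy updates [Y14] to constraints with variables on both sides. The proof of Theorem 1 is self-contained.

## 2. Two tools

**Lemma 4 (linear programs with relative error).** Consider inequalities $p_i(x)\le q_i(x)$ in $x\in\mathbb R^d_{\ge0}$, where $p_i,q_i$ are affine with all coefficients, including constants, in $[0,M]$. Let $s\le M$ be the total number of rows, variables and nonzeros, and let $\delta,\xi\in[1/M,1/2]$. In $O(s\,\delta^{-3}\log^3M)$ time one can find either

- a *solution*: $x\ge0$ with $p_i(x)+\xi\le e^{\delta}(q_i(x)+\xi)$ for all $i$; or
- a *certificate*: $y\ge0$ with $\sum_iy_i(p_i(x)-q_i(x))>0$ for all $x\in[0,M]^d$.

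*Proof.* Add $\xi$ to both sides of each row, and multiply all constants by a new variable $x_0$. Append the trivial rows $x_j\le x_j$ for $0\le j\le d$. Call the resulting linear forms $P_i,Q_i$. Put

$$\sigma=\delta/5,\quad t=\lceil C\sigma^{-1}\log M\rceil,\quad \alpha=\sigma/(3t),\quad \rho_i=P_i(x)/Q_i(x),\quad \Phi=\sum_iP_i(x)\rho_i^{\,t},$$

where $C$ is a large constant.

Start with $x=\mathbf 1$ and maintain all $P_i(x),Q_i(x)$. Store a value $\hat\rho_i$, initially $\rho_i$. Reset it to $\rho_i$ whenever $P_i(x)$ or $Q_i(x)$ has grown by a factor of at least $e^\alpha$ since the last reset. Maintain

$$U_j=\sum_i\hat\rho_i^{\,t}P_{ij},\qquad V_j=\sum_i\hat\rho_i^{\,t+1}Q_{ij}.$$

While some $j$ has $V_j>e^{3\sigma}U_j$, multiply $x_j$ by $e^\alpha$.

Throughout such an increase, $\rho_i\in e^{\pm2\alpha}\hat\rho_i$. Since $(1+1/t)e^{2\alpha(2t+1)}\le e^{3\sigma}$,

$$\frac{\partial\Phi}{\partial x_j}\le(t+1)e^{2\alpha t}U_j-t\,e^{-2\alpha(t+1)}V_j<0 .$$

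Initially $\Phi\le M^{O(t)}$, and the trivial rows give $x_j\le\Phi$. So each variable is increased, and each row is reset, $O(t\alpha^{-1}\log M)=O(\delta^{-3}\log^3M)$ times. An increase costs the size of its column, and a reset costs the size of its row. This proves the time bound.

At termination, if all $\hat\rho_i\le e^{4\sigma}$, then all $\rho_i\le e^\delta$, and $x/x_0$ is a solution. Otherwise put $y_i=\hat\rho_i^{\,t}$ and $\theta=e^{3\sigma}$. Take any $x^*\in[0,M]^d$ and set $x^*_0=1$. Summing the inequalities $\theta U_j\ge V_j$ with weights $x_j^*$ gives

$$\theta\sum_iy_i(P_i-Q_i)(x^*)\ \ge\ \sum_iy_i(\hat\rho_i-\theta)Q_i(x^*).$$

A row with $\hat\rho_i>e^{4\sigma}$ is nontrivial, so it contributes at least $e^{4\sigma t}\theta\sigma\xi$ to the right side. The negative terms total at most $e^{3\sigma t}M^{O(1)}$ in absolute value. For large $C$ the right side is positive, so $y$ is a certificate. ∎

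An equation is treated as two inequalities.

The next lemma is a sequential version of the shortcutting procedure of [A+24].

**Lemma 5 (implicit decomposition).** Consider a nonnegative flow on $m'$ arcs, from a source with no entering arcs to a sink with no leaving arcs. In $\tilde O(m')$ time one can find at most $m'$ weighted source–sink walks whose total weight is the flow value and whose total use of each arc is at most its flow. In the same time one can compute the first arc, last arc and length of every walk, or any linear combination of the walks.

*Proof.* Repeatedly delete loops and choose an internal vertex with the fewest incident arcs. Pair an entering arc with a leaving arc, and move the smaller of their flow values to a new arc representing their concatenation. Continue until the vertex is isolated, then delete it.

Each pairing exhausts an arc, so the number of arcs never grows. With $r$ internal vertices left, an elimination takes $O(m'/r)$ pairings. The final source–sink arcs are therefore described by an acyclic circuit of $O(m'\log m')$ concatenations. Evaluate it bottom-up for end arcs and lengths, and top-down for linear combinations. ∎

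## 3. Covers

Let $L=\lceil2\log_2N\rceil+1$. For large constants $C_0,C_1$, fix

$$T=\lceil C_0\log^2N\rceil,\quad R=\lceil C_0\log N\rceil,\quad \gamma=\frac1{128TR},\quad \Lambda=\Big\lceil\frac{48\ln N}{\gamma}\Big\rceil,\quad D=8\Lambda,$$

$$\kappa=\frac{32RD\Lambda}{\gamma},\qquad K=C_1T\Big(\kappa R\log N+\frac D{\gamma^2}\Big),\qquad \Gamma=KL .$$

All of these, with $1/\gamma$ in place of $\gamma$, are polylogarithmic in $N$.

A *cluster* is a set $S\subseteq V$ with a *scale* $j(S)\in\{0,\dots,L-1\}$ and weights $\tau_S:S\to\{0\}\cup[1/N,1]$. Its *terminals* are the vertices of positive weight. Distinct clusters may have the same vertex set. For a vertex function $\tau$ and a walk $P$, let $\tau(P)$ be the sum of $\tau$ over the distinct vertices of $P$.

The graph $G_j$ is $G$ with one *star* added for each cluster $S$ of scale less than $j$. The star has a new center, also called $S$. It has an edge to each terminal $v$, with

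$$\text{capacity } c_v\tau_S(v)/\Gamma\qquad\text{and}\qquad\text{length }\Gamma2^{j(S)}.$$

In $G_j$, cost counts all edges, while $\operatorname{load}$ counts only edges of $G$. A family has *congestion* at most $\chi$ if its load is at most $\chi c$ and it uses each star edge to at most $\chi$ times its capacity. For $U\subseteq V$, the graph $G_j[U]$ consists of $G[U]$ and the star edges at vertices of $U$. Put $m_U=|U|+|E(G[U])|$.

**Definition.** A *cover of scale $j$* is a family of clusters of scale $j$, together with a flow $\Pi_{S,v}$ in $G_j$ for each terminal $v$ of each cluster $S$, such that:

- **(C1)** Each vertex lies in $O(\log^2N)$ of the clusters.
- **(C2)** Each walk $P$ in $G$ of length at most $2^j$ lies in a cluster $S$ with $\tau_S(P)\ge1/2$.
- **(C3)** $\partial\Pi_{S,v}=\mathbf 1_v-\mu_S$ for a probability vector $\mu_S$ on $V$, and $\operatorname{cost}(\Pi_{S,v})\le K2^j$. The family of all flows $c_v\tau_S(v)\Pi_{S,v}$ has congestion at most $K$.
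- **(C4)** Any linear combination of the $\Pi_{S,v}$ can be computed in $\tilde O(m)$ time.

**Lemma 6 (unfolding).** Given covers of all scales, there is a linear map $\mathcal U$ from flows in $G_L$ to flows in $G$, computable in $\tilde O(m)$ time, that fixes flows in $G$. It increases neither cost nor $\|\partial g\|_1$, and it multiplies the congestion of any family by at most $3$.

*Proof.* For $j=L-1,\dots,0$, replace each signed unit of flow from $v$ to a center $S$ of scale $j$ by $\Pi_{S,v}$. This spreads the entry of $\partial g$ at $S$ according to $\mu_S$. Cost does not increase, because $K\le\Gamma$. By (C3), congestion $\chi$ becomes at most $\chi(1+K/\Gamma)$. Finally, $(1+1/L)^L<3$. ∎

## 4. A grammar for walks

Fix $j\le L$ and $U\subseteq V$, and assume that covers of all scales below $j$ are given. In this section, all vertices and arcs belong to $G_j[U]$. This restriction is our form of extraction.

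For each cluster $S$, introduce the *symbols*

- $[v,S]_i$ for $v\in S\cap U$ and $0\le i\le3$;
- $[S',S]_i$ for $1\le i\le3$ and each cluster $S'$ with $j(S')<j(S)$ and $S\cap S'\cap U\ne\emptyset$.

Introduce also their mirror images $[S,v]_i$ and $[S,S']_i$. Write arcs in round brackets. The *rules* are all instances of the following whose symbols and arcs exist, together with their mirror images:

$$\begin{aligned}
[v,S]_0&\to(v,S), &
[v,S]_i&\to[v,S]_{i-1}, &
[v,S]_i&\to(v,u)\,[u,S]_{i-1},\\
[v,S]_i&\to[v,S']_3\,[S',S]_i, &
[S',S]_i&\to[S',u]_3\,[u,S]_{i-1}.
\end{aligned}$$

Thus $[v,S]_i$ takes at most $i$ *steps* and then enters the center of $S$. A step is an arc of $G$ or a string $[v,S']_3[S',u]_3$ of smaller scale. Every rule replaces a symbol by a chain with the same two ends.

Give $[v,S]_i$ the *rank* $7j(S)+2i$ and $[S',S]_i$ the rank $7j(S)+2i-1$. Mirror images have the same rank. Every rule produces only symbols of smaller rank. By (C1), the grammar has size $\tilde O(m_U)$ and can be built in that time.

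A *detour* at $(w,S)$ is the pair of arcs $(w,S)(S,w)$.

**Lemma 7 (parsing).** Let $P$ be a nonempty $u$–$v$ walk in $G[U]$ with $\ell(P)\le2^{j-1}$. For some cluster $S$, there is a random derivation from $[u,S]_3[S,v]_3$ that produces $P$ with detours inserted, such that:

1. the expected number of detours at any $(w,S')$ is at most $2\tau_{S'}(w)\operatorname{load}_P(w)$;
2. the sum of $2^{j(S')}$ over all detours is at most $2L\,\ell(P)$.

The derivation uses $O(L)$ rules per arc of $P$.

*Proof.* We induct on $i=\lceil\log_2\ell(P)\rceil$. We show that only scales up to $i$ are used, and that the sum in part 2 is at most $2(i+1)\ell(P)$.

Take $S$ of scale $i$ from (C2). Choose a vertex $w$ of $P$ with probability $\tau_S(w)/\tau_S(P)\le2\tau_S(w)$, and insert a detour at an occurrence of $w$. This splits $P$ into two parts. Split each nonempty part at an edge containing its midpoint, writing it as $QeQ'$ with $\ell(Q),\ell(Q')\le2^{i-1}$.

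By induction, each nonempty $Q$ or $Q'$ is a step of smaller scale. So each part takes at most three steps, as the grammar requires. The loads and lengths of the pieces sum to at most those of $P$. The new detour is the only one of scale $i$, and it contributes $2^i<2\ell(P)$. Both bounds follow. At each scale, the pieces use disjoint positions of $P$ and $O(1)$ rules each, which bounds the number of rules. ∎

### The linear program

In each application we add *start rules*. These have no left side, and their right side is either a closed chain or a chain from a new source $s$ to a new sink $t$.

Give every rule a nonnegative variable. For a symbol $Z$, let $\operatorname{made}(Z)$ be the sum of the variables of rules with left side $Z$. For a symbol or arc $Z$, let $\operatorname{used}(Z)$ be the sum over its occurrences on right sides. For parameters $\chi\ge1$ and $W\ge 1/N$, both at most $N^{O(1)}$, impose

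$$\operatorname{made}(Z)=\operatorname{used}(Z),\qquad \operatorname{used}(v,S)=\operatorname{used}(S,v), \tag{1}$$

$$\operatorname{used}(v,S)\le2\chi c_v\tau_S(v),\qquad \sum_{S,v}2^{j(S)}\operatorname{used}(v,S)\le2LW, \tag{2}$$

for all symbols $Z$ and star edges $vS$. If several copies of the grammar are present, (1) is imposed on each copy, and the left sides of (2) are summed over the copies.

The expected rule counts of any weighted collection of complete derivations satisfy (1), provided their star arcs occur only in detours.

To *solve with accuracy $\eta\le 1/10$* means to apply Lemma 4 with

$$\delta=\frac{\eta}{2(r+1)},\qquad \xi=N^{-C},\qquad M=N^{C'},$$

where $r$ is the largest rank and $C'\gg C\gg1$ are constants. A quantity is *negligible* if it is at most $\xi N^{O(1)}$, with exponent independent of $C$ and $C'$. All points at which we test a certificate have entries $N^{O(1)}$, so they lie in $[0,M]^d$.

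**Lemma 8 (rounding).** From a solution of accuracy $\eta$, one can compute in linear time a flow $g$ for each copy of the grammar such that:

1. $g$ is the net flow of arc amounts $\operatorname{used}'(a)\in(1\pm\eta)\operatorname{used}(a)$;
2. $\partial g$ has negligible $\ell_1$-norm outside $\{s,t\}$;
3. restricted to star edges, these flows have total congestion $O(\eta\Gamma\chi)$ and total cost $O(\eta\Gamma LW)$.

*Proof.* Leave the start rules unchanged. Process the symbols in decreasing order of rank, using primes for updated values. Multiply the variables of all rules with left side $Z$ by

$$\lambda_Z=\frac{\operatorname{used}'(Z)+\xi}{\operatorname{made}(Z)+\xi}.$$

The numerator involves only start rules and rules already processed. By induction, $|\ln\lambda_Z|\le\delta(r+1-\operatorname{rank}Z)\le\eta/2$. This proves part 1.

We now have $\operatorname{made}'(Z)-\operatorname{used}'(Z)=(1-\lambda_Z)\xi$. For a symbol or chain from $a$ to $b$, define its boundary to be $\mathbf 1_a-\mathbf 1_b$. Every rule other than a start rule preserves boundaries. Summing over all rules gives

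$$\partial g=\sum_{\text{start rules}}(\text{variable})\cdot\partial(\text{right side})+\sum_Z\big(\operatorname{made}'(Z)-\operatorname{used}'(Z)\big)\partial Z .$$

The first sum is supported on $\{s,t\}$ and the second is negligible. This proves part 2.

By part 1 and the approximate form of the second equation in (1), the net flow on a star edge $vS$ is at most $4\eta(\operatorname{used}(v,S)+\xi)$ in absolute value. Part 3 follows from (2). ∎

In both applications below, the program also has load rows and a cost row. Suppose a certificate gives them multipliers $y^0_v$ and $\lambda^0$, and gives the rows in (2) multipliers $\pi_{S,v}$ and $\lambda^1$. Its *combined prices* are

$$y_v=y^0_v+2\sum_S\pi_{S,v}\tau_S(v),\qquad \lambda=\lambda^0+2L\lambda^1. \tag{3}$$

## 5. Building the covers

Assume that the covers of scales below $j$ are given, and put $h=2^j$. We say that $z\in\mathbb R_{\ge0}^U$ *separates* $X,Y\subseteq U$ if their distance in $G[U]$ exceeds $D$ under the edge lengths $\ell_{uv}/h+z_u+z_v$.

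The next lemma is the boosting step. Its running time depends on $\Gamma$, but its output guarantees do not.

**Lemma 9 (match or cut).** Let $\alpha,\beta\in\mathbb R^U_{\ge0}$ each have total mass $F\in[1/(4N),N^2]$. In $\tilde O(m_U)$ time one can find one of the following:

- **Match:** weighted, possibly empty walks in $G_j[U]$ between vertices of $U$, represented as in Lemma 5. Their start weights are at most $\alpha$, and their end weights are at most $\beta$. They have total weight at least $(1-4\gamma)F$, congestion at most $2\kappa$, and length at most $8Dh/\gamma^2$ each.
- **Cut:** sets $X,Y$ with $\alpha(X),\beta(Y)\ge\gamma F/4$, separated by a vector $z$ with $\langle c,z\rangle\le4DF/(\gamma\kappa)$.

*Proof.* Extend the grammar by treating a sink $t$ as a cluster of scale $j$ with vertex set $U$. Its symbols have indices up to $H=4D+1$ and have no mirror images. Its arcs $(v,t)$, for $v\in U$, are not star arcs. Add start rules with right sides $(s,v)[v,t]_H$. The size remains $\tilde O(m_U)$, and the ranks remain polylogarithmic.

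Impose (1) and (2) with $\chi=\kappa$ and $W=4DhF/\gamma$. Require the vector $\operatorname{used}$ on arcs of $G$ to have load at most $\kappa c$ and cost at most $W$. Also impose

$$\operatorname{used}(s,v)\le\alpha_v,\qquad \operatorname{used}(v,t)\le\beta_v,\qquad (1-\gamma)F\le\sum_v\operatorname{used}(s,v). \tag{4}$$

Solve with accuracy $\eta$ equal to a small constant times $\gamma/(\Gamma L)$.

*Suppose we get a solution.* Apply Lemma 8. Up to negligible errors, the flows on the source arcs are at most $(1+3\eta)\alpha$ and sum to at least $(1-\gamma-3\eta)F$. The same holds for the sink arcs and $\beta$. Deleting $s$ and $t$ therefore leaves a flow $g$ in $G_j[U]$ with congestion at most $2\kappa$, cost at most $2W$, and

$$\|\partial g-(\alpha-\beta)\|_1\le3\gamma F .$$

Orient the edges along $g$, and attach source arcs carrying $\alpha$ and sink arcs carrying $\beta$. Restore conservation with extra source and sink arcs of total flow at most $3\gamma F$. Apply Lemma 5. Discard the walks that use an extra arc. Also discard those longer than $2W/(\gamma F)=8Dh/\gamma^2$, whose weight is at most $\gamma F$. The remaining walks form a Match.

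*Suppose we get a certificate.* Let $y,\lambda$ be its combined prices, and let $p_v,p'_v,\nu$ be the multipliers of (4). Testing at zero shows that $\nu>0$. Normalize to $\nu=1$. The same test gives

$$\kappa\langle y,c\rangle+\lambda W+\langle p,\alpha\rangle+\langle p',\beta\rangle<(1-\gamma)F. \tag{5}$$

Let $P$ be a possibly empty $u$–$v$ path in $G[U]$ with $\ell(P)\le Dh$. Repeatedly remove its longest prefix of length at most $h/2$, and then one more edge. This cuts $P$ into at most $H$ pieces, and by Lemma 7 each nonempty piece is a step. Test the certificate at the expected rule counts of this derivation, multiplied by $4F/\gamma$. By Lemma 7 and (3),

$$\frac{4F}{\gamma}\Big(\langle y,\operatorname{load}_P\rangle+\lambda\ell(P)+p_u+p'_v-1\Big)+F>0 .$$

By (5), $\lambda\ell(P)\le\gamma/4$. Hence

$$\langle y,\operatorname{load}_P\rangle+p_u+p'_v>1-\gamma/2. \tag{6}$$

Let $\theta$ be least such that $X=\{v:p_v\le\theta\}$ has $\alpha(X)\ge\gamma F/4$. Define $\theta'$ and $Y$ in the same way from $p'$ and $\beta$. Then $\langle p,\alpha\rangle\ge\theta(1-\gamma/4)F$, and likewise for $\theta'$. So (5) gives $\theta+\theta'\le1-3\gamma/4$.

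By (6), every $X$–$Y$ path $P$ has $\ell(P)>Dh$ or $\langle y,\operatorname{load}_P\rangle>\gamma/4$. Thus $z=4Dy/\gamma$ separates $X$ and $Y$. The bound on $\langle c,z\rangle$ follows from (5). ∎

**Lemma 10 (cut-matching game).** Let $\tau:V\to\{0\}\cup[1/N,1]$, put $A(v)=c_v\tau(v)$, and suppose $A(U)>0$. In $\tilde O(m_U)$ time, with high probability, one can find one of the following:

- **Cut:** sets $X,Y\subseteq U$ with $A(X),A(Y)\ge\gamma A(U)/16$, separated by $z$ with $\langle c,z\rangle\le2DA(U)/(\gamma\kappa)$.
- **Mix:** a set $U^+\subseteq U$ with $A(U\setminus U^+)\le8\gamma TA(U)$, a probability vector $\mu$, and flows $\Pi_v$ in $G_j[U]$ for $v\in U^+$, with
$$\|\partial\Pi_v-(\mathbf 1_v-\mu)\|_1\le N^{-5},\qquad \operatorname{cost}(\Pi_v)\le8TDh/\gamma^2 .$$
The family $(A(v)\Pi_v)$ has congestion at most $4\kappa T$. Linear combinations of the $\Pi_v$ take $\tilde O(m_U)$ time.

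*Proof.* We maintain weights $a_t$ on $U$. For each $v$ with $a_t(v)>0$, we implicitly maintain a probability vector $\phi_t(v)$ and a flow $\Pi_t(v)$ with boundary $\mathbf 1_v-\phi_t(v)$. Initially $a_0=A|_U$, $\phi_0(v)=\mathbf 1_v$ and $\Pi_0(v)=0$. Let $\mu_t$ be the $a_t$-weighted mean of the $\phi_t(v)$.

*One round.* In round $t=0,\dots,T-1$, draw uniform signs $\sigma\in\{\pm1\}^U$ and compute $p(v)=\langle\phi_t(v)-\mu_t,\sigma\rangle$. Let $\theta$ be a weighted median of $p$. Write $a_t=\alpha+\beta$ with equal masses, where $\alpha$ is supported on $\{p\le\theta\}$ and $\beta$ on $\{p\ge\theta\}$. Apply Lemma 9, and stop if it returns a Cut.

Otherwise, let $w_P$ be the weight of walk $P$, and let $a_{t+1}(v)\le a_t(v)$ be the total weight of walk ends at $v$. For an end of $P$ at $v$, let $u$ be the other end and let $P_v$ be $P$ directed away from $v$. Summing over the ends at $v$, set

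$$\phi_{t+1}(v)=\sum\frac{w_P}{a_{t+1}(v)}\cdot\frac{\phi_t(v)+\phi_t(u)}2,\qquad
\Pi_{t+1}(v)=\sum\frac{w_P}{a_{t+1}(v)}\cdot\frac{\Pi_t(v)+P_v+\Pi_t(u)}2 .$$

This preserves the boundary condition. The recurrences have total size $\tilde O(m_U)$. Evaluating them forwards gives the projections $p$. Evaluating them backwards, with Lemma 5, gives linear combinations of the $\phi_t(v)$ and of the $\Pi_t(v)$.

*Mass, cost and congestion.* We have $a_t(U)\ge(1-4\gamma t)A(U)\ge A(U)/2$. So each call has $A(U)/4\le F\le A(U)/2$, and a Cut satisfies the stated bounds.

If all rounds finish, return $U^+=\{v:a_T(v)\ge A(v)/2>0\}$, $\mu=\mu_T$ and $\Pi_v=\Pi_T(v)$. The weight $A(U\setminus U^+)$ is at most twice the lost mass. Each round adds at most $8Dh/\gamma^2$ to the largest cost. Edge by edge,

$$\sum_va_{t+1}(v)|\Pi_{t+1}(v)|\le\sum_va_t(v)|\Pi_t(v)|+\sum_Pw_P|P| .$$

So $(a_T(v)\Pi_v)$ has congestion at most $2\kappa T$, which gives the congestion bound.

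*Mixing.* Let $\Psi_t=\sum_va_t(v)\|\phi_t(v)-\mu_t\|_2^2$, and set $\Psi$ to zero after a Cut. Write $u_P,v_P$ for the ends of $P$. Convexity and the parallelogram law give

$$\Psi_t-\Psi_{t+1}\ge\sum_v(a_t-a_{t+1})(v)\|\phi_t(v)-\mu_t\|_2^2+\frac12\sum_Pw_P\|\phi_t(u_P)-\phi_t(v_P)\|_2^2. \tag{7}$$

Put $I=\sum(a_t-a_{t+1})p^2$ and $J=\sum a_{t+1}(p-\theta)^2$. The ends of each walk lie on opposite sides of $\theta$, so

$$J\le\sum_Pw_P(p(u_P)-p(v_P))^2 .$$

Since $\sum a_tp=0$ and at least half of the mass survives the round, Cauchy–Schwarz gives $a_{t+1}(U)\theta^2\le2I+2J$. Therefore

$$\sum a_tp^2\le I+2J+2a_{t+1}(U)\theta^2\le5I+6J. \tag{8}$$

By Hoeffding's inequality, with probability at least $1-N^{-2}$, every vector $x$ of the form $\phi_t(u)-\phi_t(v)$ or $\phi_t(v)-\mu_t$ has $\langle x,\sigma\rangle^2\le O(\log N)\|x\|_2^2$. On this event, (7) and (8) give

$$\sum a_tp^2\le O(\log N)(\Psi_t-\Psi_{t+1}).$$

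This also holds if the round ends in a Cut. The left side has conditional expectation $\Psi_t$ and never exceeds $N\Psi_t$. Hence $\mathbb E\Psi_{t+1}\le(1-\Omega(1/\log N))\,\mathbb E\Psi_t$.

Since $\Psi_0\le N^2$, Markov's inequality gives $\Psi_T\le N^{-13}$ with high probability. Every $v\in U^+$ has $a_T(v)\ge1/(2N)$, so $\|\phi_T(v)-\mu_T\|_1\le N^{-5}$. ∎

**Proposition 11.** Covers of all scales can be built in $\tilde O(m)$ time with high probability.

*Proof.* We build scale $j$ from the smaller scales, in *levels*. Each level has a vector $\tau:V\to\{0\}\cup[1/N,1]$, starting with $\tau=\mathbf 1$. Put $A(v)=c_v\tau(v)$.

*One level.* Run the following recursion $R$ times independently, each time starting from $U=V$. Apply Lemma 10 to $U$.

- On Mix, output the cluster $S=U$, with $\tau_S=\tau$ on $U^+$ and $\tau_S=0$ elsewhere.
- On Cut, compute distances $d$ from $X$ in $G[U]$ under the lengths $\ell_{uv}/h+z_u+z_v$. Draw $\theta$ uniformly from $(0,D)$, and recurse on $\{d\le\theta\}$ and $\{d>\theta\}$.

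One child contains $X$ and the other contains $Y$. So each has positive weight, at most $(1-\gamma/16)A(U)$. Positive weights lie in $[1/N,N^2]$, so the depth is at most $\Lambda$. The sets at one depth are disjoint, so a level takes $\tilde O(m)$ time.

Let $z^*$ be the sum, over all runs, of every Cut vector $z$ and of the restriction of $\tau$ to every set $U\setminus U^+$. Then

$$\langle c,z^*\rangle\le R\Big(\frac{2D\Lambda}{\gamma\kappa}+8\gamma T\Big)A(V)=\frac{A(V)}8 .$$

The next level uses $\tau'=\min(1,4z^*)$, with entries below $1/N$ set to zero. Since $\langle c,\tau'\rangle\le\langle c,\tau\rangle/2$, the vector becomes zero after $O(\log N)$ levels, and we stop. Each run partitions $V$, which proves (C1).

*Property (C2).* Call $v$ *safe* in a run if $|d(v)-\theta|>2$ at every split of a set containing $v$. Conditional on the past, a split violates this with probability at most $4/D$. So $v$ is safe with probability at least $1-4\Lambda/D=1/2$. With high probability, at every level every vertex is safe in some run.

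Let $P$ be a walk with $\ell(P)\le h$. At some level, $\tau(P)\ge1>\tau'(P)$. At this level $z^*(P)<1/2$. Otherwise, either some entry of $\tau'$ on $P$ equals $1$, or $\tau'(P)\ge2-n/N\ge1$.

Choose a run in which the first vertex of $P$ is safe. At a split of a set containing $P$, any two vertices of $P$ are at distance at most $1+2z^*(P)<2$. So $P$ stays in one child. It therefore ends inside an output cluster $S$, and $\tau_S(P)\ge\tau(P)-z^*(P)\ge1/2$.

*Properties (C3) and (C4).* Take $\mu_S=\mu$. Obtain $\Pi_{S,v}$ from $\Pi_v$ by correcting its boundary error along a fixed spanning tree of $G$. This adds cost at most $N^{-3}$ to each flow and total congestion at most $1$ per run.

Different clusters of one run load disjoint vertex sets and use disjoint star edges. So the total congestion is $O(\log N)\cdot R(4\kappa T+1)\le K$. Each cost is at most $8TDh/\gamma^2+1\le Kh$. To evaluate a linear combination, evaluate it in each cluster, add the boundary errors, and correct them in one pass over the tree. ∎

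## 6. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** Build all the covers. For a family of flows in $G$, write

$$\|f\|=\max\Big(\max_v\frac{\operatorname{load}_f(v)}{c_v},\ \frac{\operatorname{cost}(f)}B\Big).$$

Suppose $f^0$ routes the demands and $\|f^0\|\le\rho$, where $1\le\rho\le N^{O(1)}$. We show how to obtain, in $\tilde O(km\varepsilon^{-3})$ time, either outcome (b) or a routing of norm at most $1+\varepsilon\rho/4$. This suffices: a spanning-tree routing has $\rho\le N^{O(1)}$, and $O(\log N)$ repetitions bring $\rho$ below $1+\varepsilon$.

View each $f_i^0$ as a nonnegative vector on arcs, and let $\bar a$ be the reverse of arc $a$. Take one copy of the grammar per commodity, with $j=L$ and $U=V$. Add all start rules with closed right sides $[v,S]_3[S,v]_3$, and new variables $d_i(a)\ge0$ for the arcs of $G$. Impose (1) and (2) with $\chi=1+\rho$ and $W=(1+\rho)B$, together with

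$$\operatorname{used}_i(a)=d_i(a)+f_i^0(\bar a),\qquad \operatorname{load}_d\le c,\qquad \operatorname{cost}(d)\le B. \tag{9}$$

Solve with accuracy $\eta$ equal to a small constant times $\varepsilon/(\Gamma L)$. The program has size $\tilde O(km)$, so Lemma 4 gives the time bound.

*Suppose we get a solution.* Let $g_i$ be the flows from Lemma 8, with parts $g_i^G$ on $G$ and $g_i^\star$ on the stars. Put

$$f_i=f_i^0+\mathcal Ug_i=(f_i^0+g_i^G)+\mathcal Ug_i^\star .$$

By (9), $g_i^G$ cancels $f_i^0$ up to relative error. Precisely, on an edge $e$ with arcs $a,\bar a$,

$$|f_i^0(e)+g_i^G(e)|\le(1+3\eta)\big(d_i(a)+d_i(\bar a)\big)+3\eta|f_i^0(e)|+\xi .$$

By Lemmas 6 and 8, $\|\mathcal Ug^\star\|=O(\eta\Gamma L\rho)$, and $\partial f_i-b_i$ is negligible. Correct this error along a spanning tree. The result routes the demands exactly and has norm at most $1+O(\eta\Gamma L\rho)\le1+\varepsilon\rho/4$.

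*Suppose we get a certificate.* We show that its combined prices satisfy (b). Let $f$ be any routing of the demands. Cancelling cycles only lowers loads and cost, so we may assume that each $f_i$ is acyclic. Its entries are then at most $N^2$.

The arc vector $a\mapsto f_i(a)+f_i^0(\bar a)$ is a nonnegative circulation. Decompose it into simple directed cycles, allowing two-arc cycles. Each has length at most $N^2\le2^{L-1}$, so Lemma 7 parses it. Take the expected rule counts, and set $d=f$. This point satisfies all the equations in (1) and (9). Summed over the commodities, it also satisfies

$$\operatorname{used}(v,S)\le2\tau_S(v)\big(\operatorname{load}_f(v)+\rho c_v\big),\qquad \sum_{S,v}2^{j(S)}\operatorname{used}(v,S)\le2L\big(\operatorname{cost}(f)+\rho B\big).$$

So, in the rows of (2), the left side minus the right side is at most $2\tau_S(v)(\operatorname{load}_f(v)-c_v)$ and $2L(\operatorname{cost}(f)-B)$, respectively. The certificate and (3) now give

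$$\langle y,\operatorname{load}_f-c\rangle+\lambda(\operatorname{cost}(f)-B)>0 .\qquad∎$$

**Edge form.** Theorem 1 also holds for edge capacities $u_e$, with $|f|$ in place of $\operatorname{load}_f$ and with prices on edges. To see this, subdivide each edge $e$ by a vertex $x_e$ of capacity $2u_e$, split its length equally, and give each original vertex $v$ capacity $\sum_{e\ni v}u_e$. Convert prices by $y_e=2y_{x_e}+y_v+y_w$ for $e=vw$. Here and below, we rescale the data and replace $N$ by a fixed power of $N$ when needed.

**Proof of Corollary 2.** For part 1, delete elements of capacity zero. If the budget is zero, delete the elements of positive cost and set the budget to $1$. We may assume that the remaining graph is connected.

Attach new pendant terminals of sufficient capacity to $s$ and $t$. Subdivide each original edge by a vertex carrying its capacity and cost. The flow through a nonterminal vertex is half its load, so let $c_v$ be twice its capacity. Give each edge the average cost of its endpoints, plus $\varepsilon N^{-O(1)}$ to make the length positive. The extra terms add at most $\varepsilon B$ to the cost of any flow that obeys the capacities.

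The optimal value lies between $N^{-O(1)}$ and $N^{O(1)}$. Binary search on it using Theorem 1 with budget $(1+\varepsilon)B$. Divide the best flow found by $(1+\varepsilon)^2$, and rescale $\varepsilon$.

For part 2, let $s,t$ be nonadjacent and let $u_v$ be the vertex capacities. For a guess $F\ge1$, use demand $F(\mathbf 1_s-\mathbf 1_t)$, unit lengths, $B=nF$, $c_s=c_t=F$, and $c_v=2u_v$ elsewhere. Outcome (a) shows that every vertex cut has capacity at least $F/(1+\varepsilon)$.

In outcome (b), test the prices on a simple $s$–$t$ path carrying $F$ units. This shows that the internal vertices of every such path have total price greater than $\frac1F\sum_{v\ne s,t}u_vy_v$. A uniformly random threshold on $y$-distance from $s$, between $0$ and the distance to $t$, therefore gives a vertex cut of expected capacity below $F$. One sweep finds the best threshold. Binary search on $F$ completes the proof. ∎

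## 7. Proof of Theorem 3

We use one external algorithm, for transshipment [L20]. Given a demand $r$ and polynomially bounded positive edge lengths, it finds in $\tilde O(m)$ time, with high probability, a potential $\zeta\in\mathbb R^V$ with two properties. The difference $|\nabla_e\zeta|$ across each edge is at most its length, and $\langle r,\zeta\rangle$ is at least half the minimum uncapacitated cost of routing $r$.

Constants in this section may depend on $p$. Let $q=p/(p-1)$, $q_0=\min(q,2)>1$ and $\omega_e=w_e^{1-q}$. By convex duality,

$$\mathcal E(\psi)=\frac1q\sum_e\omega_e|\nabla_e\psi|^q-\langle b,\psi\rangle$$

has minimum $-\mathrm{OPT}/p$. We start at $\psi=0$, only decrease $\mathcal E$, and keep one coordinate of $\psi$ at zero. Since $q>1$, the inequality $\mathcal E(\psi)\le0$ forces $\|\psi\|_\infty\le N^{O(1)}$.

For the current $\psi$, define

$$f_e=\omega_e\operatorname{sgn}(\nabla_e\psi)|\nabla_e\psi|^{q-1},\qquad r=b-\partial f,\qquad g_e(t)=\omega_et^2(|\nabla_e\psi|+|t|)^{q-2},$$

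with $g_e(0)=0$, and put $g(\zeta)=\sum_eg_e(\nabla_e\zeta)$. We use the standard estimate behind iterative refinement [AKPS19]: the first-order Taylor remainder of $|a+t|^q$ at $a$ is $\Theta(t^2(|a|+|t|)^{q-2})$. It gives

$$\mathcal E(\psi+\zeta)=\mathcal E(\psi)-\langle r,\zeta\rangle+\Theta(g(\zeta)). \tag{10}$$

Differentiation shows that, for $t>0$,

$$q_0\le tg_e'(t)/g_e(t)\le\max(q,2). \tag{11}$$

**One step.** Suppose that the gap $\mathcal E(\psi)-\min\mathcal E$ lies in $[\Delta,2\Delta]$, with $\Delta\ge N^{-O(1)}$. Let $I$ be a sufficiently large multiple of $\log N$. Replace each edge $e$ by parallel edges indexed by the integers $|i|\le I$, with length $2^i$ and capacity $u_{e,i}=g_e(2^i)/2^i$. Put

$$\hat g_e(t)=\sum_iu_{e,i}(|t|-2^i)^+,\qquad \hat g(\zeta)=\sum_e\hat g_e(\nabla_e\zeta).$$

By (11), the capacities grow geometrically in $i$, so $\hat g_e=O(g_e)$. Conversely,

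$$g_e(t)\le O(\hat g_e(t))+\Delta/m\qquad\text{for }|t|\le2^I. \tag{12}$$

Indeed, if $|t|<2^{1-I}$, then $g_e(t)\le\Delta/m$. Otherwise, use the term with $|t|/4<2^i\le|t|/2$.

Apply the edge form of Theorem 1 with $\varepsilon=1/2$, budget $\Delta$ and demand $C_2r$, where $C_2$ is a large constant. All data are polynomially bounded after rescaling.

Outcome (a) is impossible. Let $\zeta^*$ be an optimal step. By (10), $\langle r,\zeta^*\rangle\ge\Delta+\Omega(g(\zeta^*))$. A flow $f'$ as in (a) would give

$$C_2\langle r,\zeta^*\rangle\le\sum_{e,i}|f'_{e,i}|\Big(2^i+(|\nabla_e\zeta^*|-2^i)^+\Big)\le2\big(\Delta+\hat g(\zeta^*)\big)=O(\langle r,\zeta^*\rangle),$$

which is false for large $C_2$.

So we obtain prices. Normalize them so that $\langle y,u\rangle+\lambda\Delta=\Delta$. Then $\lambda\le1$, and routing $r$ under the lengths $y_{e,i}+2^i$ costs more than $\Delta/C_2$. These lengths are polynomially bounded. The transshipment algorithm returns $\zeta$ with

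$$\langle r,\zeta\rangle\ge\frac{\Delta}{2C_2},\qquad \hat g(\zeta)\le\langle y,u\rangle\le\Delta .$$

The term $i=0$ gives $|\nabla_e\zeta|\le1+\Delta/u_{e,0}\le2^I$. Thus (12) gives $g(\zeta)=O(\Delta)$. By (10) and (11), for $0<s\le1$,

$$\mathcal E(\psi+s\zeta)\le\mathcal E(\psi)-\frac{s\Delta}{2C_2}+O(s^{q_0}\Delta).$$

A small constant $s$ therefore reduces the gap by a constant factor. We do not know $\Delta$, so we try all $O(\log N)$ relevant powers of two and keep the best point, including $\psi$ itself.

**Recovering the flow.** For any constant $C_3$, after $O(\log N)$ steps the gap is at most $\Delta_0=N^{-C_3}$. Apply (10) with $\zeta=\pm\Delta_0^{1/q_0}\mathbf 1_v$. This gives $|r_v|\le N^{O(1)}\Delta_0^{1-1/q_0}$, with the exponent $O(1)$ independent of $C_3$. Also,

$$\frac1p\sum_ew_e|f_e|^p=-\mathcal E(\psi)-\langle r,\psi\rangle\le\frac{\mathrm{OPT}}p+|\langle r,\psi\rangle| .$$

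Add to $f$ the spanning-tree flow that routes $r$. The result routes $b$ exactly. Since $\mathrm{OPT}\ge N^{-p}$, for large $C_3$ its objective is at most $(1+1/N)\,\mathrm{OPT}$. ∎
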